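\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\im}{Im}
\renewcommand{\thepart}{\Roman{part}}

\begin{document}

\title[Holomorphic metrics and conformal symmetry]{Algebraic units,\\
holomorphic Riemannian metrics, and\\
compact conformally symmetric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every complex dimension $n\ge5$ we construct a compact complex manifold
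with a holomorphic Riemannian metric which is not locally homogeneous on any
nonempty open set. If $n\ge6$, the metric may be chosen Ricci-flat. This
disproves the conjecture that holomorphic Riemannian metrics on compact complex
manifolds are always locally homogeneous. The conjecture is known to hold for
$n\le3$, so that only the case $n=4$ remains undecided.

Our metrics carry null parallel distributions, and compactness is achieved
with the aid of algebraic units. Over the reals, the same tools settle two
questions about compact manifolds with parallel Weyl tensor that are neither
conformally flat nor locally symmetric. First, the canonical codimension-one
foliation of such a manifold of Olszak rank one can have all leaves dense.
Secondly, locally homogeneous manifolds of this kind exist in every dimension
$n\ge5$, even or odd, and they may have rank one if $n\ge7$.
\end{abstract}

\maketitle

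\section*{Introduction}
Our main result, Theorem~\ref{main}, provides compact complex manifolds, of
all dimensions $n\ge5$, with holomorphic Riemannian metrics that are nowhere
locally homogeneous. A second result, Theorem~\ref{dense}, shows that the
fibration theorem for compact conformally symmetric manifolds of rank one
fails in the case which it had left open. Both are obtained by forming compact
quotients of metrics with null parallel distributions. We now give the
background.

A pseudo-Riemannian manifold of dimension $n\ge4$ is {\it essentially
conformally symmetric}, or {\it ECS}, if its Weyl tensor $W$ is parallel and
nonzero, while its curvature tensor is not parallel. The local classification
of ECS metrics \cite{roter,dr07,dr09} rests on two families of metrics with
null parallel distributions: Roter's plane waves, and the Riemann extensions of
Patterson and Walker \cite{pw}. Derdzinski and Roter \cite{dr07} asked whether
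an ECS manifold can be compact, and later found compact examples \cite{dr10}.
We pursue the compactness problem for metrics of these two general types, over
$\R$ and over $\C$.

Over $\C$, compactness has been expected to impose strong rigidity. A {\it
holomorphic Riemannian metric\/} is a holomorphic field of nondegenerate
symmetric complex-bilinear forms on the holomorphic tangent bundle. A compact
K\"ahler manifold admitting one is covered by a torus \cite{iko}, and so is a
compact complex surface \cite{du01}. Dumitrescu \cite{du07} proved that every
such metric on a compact complex threefold is locally homogeneous, which led to
the uniformization theorem of Dumitrescu and Zeghib \cite{dz}. Local
homogeneity has been conjectured to persist in higher dimensions; see the open
problems in the survey of Biswas and Dumitrescu \cite{bd}. Inhomogeneous
holomorphic {\it connections\/} were known on some elliptic surfaces
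\cite{du10}, but those surfaces carry no holomorphic metrics.

Theorem~\ref{main} refutes the conjecture for every $n\ge5$ and, even among
Ricci-flat metrics, for every $n\ge6$. The five-dimensional metric is
\[
dx^2+\,2\,dz\,dy\,+\,2\,dt\,ds\,+\,e^{2\pi ix}\vartheta(z)\,dt^2,
\]
where $\vartheta$ is Jacobi's theta function. Its Ricci tensor vanishes exactly
at the zeros of $\vartheta$. The six-dimensional Ricci-flat metric is a Riemann
extension of a flat connection, of the kind used in \cite{dr07}, and the rank
of its Weyl tensor drops from $2$ to $1$ along a hypersurface. We do not decide
the conjecture for $n=4$.

We return to the real case. On an ECS manifold, the $1$-forms $\xi$ such that
$\xi\wedge W(u,u',\cdot\,,\cdot\,)=0$ for all vectors $u,u'$ correspond, under
the metric, to a null parallel distribution $\D$, discovered by Olszak
\cite{olszak}. Its dimension, $1$ or $2$, is called the {\it rank\/} of the
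manifold. Compact rank-one ECS manifolds exist in all dimensions $n\ge5$
\cite{dt-new}. Derdzinski and Terek \cite{dt-top} showed that, up to a two-fold
covering, the leaves of $\D^\perp$ on such a manifold are the fibres of a
bundle over the circle, {\it unless the manifold is locally homogeneous and has
no compact leaf}. They excluded this exception under a genericity assumption on
$W$ \cite{dt-metric}. They also found compact locally homogeneous ECS manifolds
\cite{dt-hom}, all odd-dimensional and of rank two (see \cite{dt-corr}), and
asked whether there are even-dimensional ones.

By Theorem~\ref{dense}, the exceptional case does occur: there is a compact
rank-one ECS manifold, of dimension $100$, in which every leaf of $\D^\perp$ is
dense. Theorem~\ref{alldim} gives compact locally homogeneous ECS manifolds in
all dimensions $n\ge5$, of rank one whenever $n\ge7$.

After two preliminary sections, Part I supplies the lattices needed later.
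Parts II and III deal with holomorphic and ECS metrics, respectively, and are
independent of each other.

\section{Preliminaries}\label{prel}
Manifolds are connected. Geometric objects are of class $C^\infty$ in the real
case and holomorphic in the complex case, where dimensions are counted over
$\C$. Products of differentials are symmetric products. A metric is {\it
locally homogeneous\/} if any point can be sent to any other by an isometry
between open sets.

As in \cite{dr07}, the curvature and Ricci tensors are given by
\[
R(u,v)=\nabla_{\!v}\nabla_{\!u}-\nabla_{\!u}\nabla_{\!v}+\nabla_{[u,v]},
\qquad\rho(u,w)=\operatorname{tr}\,[v\mapsto R(u,v)w],
\]
and $R(u,v,w,w')=g(R(u,v)w,w')$. For symmetric $2$-tensors $a,b$ we set
\[
(a\wedge b)_{jklm}=a_{jl}b_{km}-a_{jm}b_{kl}-a_{kl}b_{jm}+a_{km}b_{jl}.
\]
When the scalar curvature vanishes, $W=R-(n-2)^{-1}g\wedge\rho$. The {\it
image\/} of $R$ or $W$ at a point is the span of the $2$-forms obtained by
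fixing the first two arguments, and its dimension is denoted by $\rank R$ or
$\rank W$.

\section{A class of Walker metrics}\label{walk}
Let $V$ be a real or complex vector space with a nondegenerate symmetric
bilinear form $\la\,,\ra$, and let $\gamma$ be the corresponding constant
metric. We adjoin two scalar variables $t,s$, with $t$ ranging over a connected
open set. Any function $\kappa$ of $t$ and $v\in V$ gives rise to the metric
\begin{equation}\label{met}
g\,=\,\kappa\,dt^2+\,2\,dt\,ds\,+\,\gamma.
\end{equation}
We write $\grad\kappa$, $b$ and $\Delta\kappa$ for the gradient, Hessian and
Laplacian of $\kappa$ along $(V,\gamma)$. The following facts are classical.

\begin{lemma}\label{curv}
For the metric \eqref{met},
\begin{enumerate}
\item[(a)] $dt$ is parallel, and so is $dt\wedge\la e,dv\ra$ for every
$e\in V$;
\item[(b)] each level set of $t$ is totally geodesic, and inherits the standard
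flat connection of the affine space of pairs $(s,v)$;
\item[(c)] $2R=-\,dt^2\wedge b$ and\/ $2\rho=-(\Delta\kappa)\,dt^2$;
\item[(d)] $\rank R=\rank b$ and, where this rank is at least $2$, the
$1$-forms having zero exterior product with the whole image of $R$ are the
multiples of $dt$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among $\partial_t,\partial_s$ and the constant fields $e\in V$, the only
covariant derivatives which may be nonzero are
\begin{equation}\label{lcc}
2\nabla_{\!\partial_t}\partial_t=\kappa_t\,\partial_s-\grad\kappa,\qquad
2\nabla_{\!\partial_t}e=2\nabla_{\!e}\partial_t=(d_e\kappa)\,\partial_s.
\end{equation}
Thus, $\nabla dt=0$, and $\nabla\la e,dv\ra$ is a multiple of $dt\otimes dt$.
This gives (a), while (b) is immediate from \eqref{lcc}. Also, $\partial_s$ is
parallel, $R(e,e')=0$ and $2R(\partial_t,e,\partial_t,e')=-b(e,e')$ for
$e,e'\in V$, which proves (c). By (c), the image of $R$ consists of the forms
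$dt\wedge b(e,\cdot\,)$. Two linearly independent forms of this type have only
the multiples of $dt$ as common factors, and (d) follows.
\end{proof}

\part{ALGEBRAIC UNITS}
The material of this part is standard. It tells us when a diagonal linear
action preserves a lattice, and how to build a compact manifold from it.

\section{Weights and lattices}\label{wlat}
Let $K\subset\R$ be either $\Q(\sqrt5)$ or $\Q(\cos(2\pi/7))$. This is a totally
real Galois extension of $\Q$, of degree $d=2$ or $d=3$. We fix a generator
$\sigma$ of its Galois group. Let $\mathcal{O}$ be the ring of integers of $K$,
and $U$ the group of those units of $\mathcal{O}$ all of whose conjugates are
positive. By Dirichlet's unit theorem, the mapping
\[
\ve\,\mapsto\,(\log\ve,\,\log\sigma(\ve),\,\dots,\,\log\sigma^{d-1}(\ve))
\]
identifies $U$ with a lattice in the hyperplane $E\subset\R^d$ on which the
coordinates add up to $0$. The coordinates restrict to linear functionals
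$\ell_1,\dots,\ell_d$ on $E$, with
\begin{equation}\label{sum}
\ell_1+\dots+\ell_d=0.
\end{equation}
By a {\it weight\/} we mean an integer combination of the $\ell_j$. A {\it
list\/} is a finite family of weights, with repetitions allowed. We call it
{\it cyclic\/} if the cyclic permutation of $\ell_1,\dots,\ell_d$ leaves it
unchanged, counting multiplicities.

\begin{lemma}\label{latt}
Let a real vector space $H$ have a basis indexed by a cyclic list, and let
$\ve\in U$ multiply the basis vector of any entry $\omega$ by
$\exp\omega(\ve)$. Then $H$ contains a $U$-invariant lattice.
\end{lemma}

\begin{proof}
Since $d$ is prime and no nonzero weight is fixed by the cyclic permutation,
the list is a union of zero entries and of orbits with $d$ elements. On the
line of a zero entry $U$ acts trivially. For the orbit of
$\omega=\sum m_j\ell_j\ne0$, define $\chi:U\to U$ by
$\chi(\ve)=\prod\sigma^{j-1}(\ve)^{m_j}$. The eigenvalues of $\ve$ on the
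corresponding copy of $\R^d$ are the conjugates $\sigma^k(\chi(\ve))$,
$0\le k<d$. Hence $U$ preserves the lattice formed by the vectors
$(\xi,\sigma(\xi),\dots,\sigma^{d-1}(\xi))$ with $\xi\in\mathcal{O}$.
\end{proof}

\begin{remark}\label{susp}
Suppose that a discrete group $G$ acts freely, properly and cocompactly on a
manifold $B$, and linearly on a real vector space $H$, preserving a lattice
$\Lambda$. Then $\Lambda\rtimes G$ acts freely, properly and cocompactly on
$B\times H$, as one sees dividing first by $\Lambda$. The quotient is a bundle
over $B/G$ with the torus $H/\Lambda$ as its fibre.
\end{remark}

\part{HOLOMORPHIC RIEMANNIAN METRICS}
On a compact K\"ahler manifold, a nontrivial holomorphic section of a flat line
bundle has no zeros. This is well known to fail on Kodaira's surfaces
\cite{kodaira}. We first produce a flat compact holomorphic Riemannian manifold
that fibres over a Kodaira surface, and so has a section with zeros. We arrange
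for the monodromy of the line bundle to consist of algebraic units, which lets
the section serve as the function $\kappa$ in \eqref{met}.

\section{Two flat quotients}\label{flat}
Throughout Part II,
\begin{equation}\label{lam}
\lambda=(3+\sqrt5)/2,\qquad\beta=\pi^{-1}\log\lambda,\qquad
L=\Z+i\beta\Z\subset\C.
\end{equation}
Let the space $V$, its metric $\gamma$ and a linear automorphism $J$ of $V$ be
given by one of the following two lines:
\[
\begin{array}{llll}
\mathrm{(I)}&\C^3,&\gamma=dx^2+2\,dz\,dy,&
J(z,x,y)=(z,\,x+z,\,y-x-z/2),\\[3pt]
\mathrm{(II)}&\C^4,&\gamma=2\,dx\,dq+2\,dz\,dp,&
J(z,x,p,q)=(z,\,x+z,\,p-q,\,q).
\end{array}
\]
In either case we also allow $V$ to have an additional orthogonal summand
$\C^k$, with the standard sum-of-squares metric, on which $J$ is the identity.
Substitution shows that $J^*\gamma=\gamma$.

Let $\Pi\subset V$ be the group of vectors with $z\in\Z$, $x\in L$, and all
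other coordinates in $\frac12L$. It is a lattice in the real hyperplane
$\im z=0$. Both $J$ and $J^{-1}$ map $\Pi$ into itself. (In case (I),
$J^{-1}(z,x,y)=(z,x-z,y+x-z/2)$.) We define an affine isometry $T$ of $V$ by
\[
Tv=Jv+v_0,
\]
where $v_0$ has the coordinates $z=i$, $x=i/2$, and all others equal to $0$.
Since $T$ normalizes the translation group $\Pi$, together they generate a
semidirect product $G=\Pi\rtimes\Z$.

\begin{lemma}\label{group}
The group $G$ acts on $(V,\gamma)$ by holomorphic isometries, freely, properly
and cocompactly. There is a homomorphism $\mu:G\to\Z$ with $\mu(T)=0$ and\/
$\mu(v)=\beta^{-1}\im x(v)$ for $v\in\Pi$.
\end{lemma}

\begin{proof}
The function $\im z$ descends to a proper function on the manifold $V/\Pi$, and
$T$ increases it by $1$. This proves the first claim. For $v\in\Pi$ we have
$x(Jv)=x(v)+z(v)$, with $z(v)$ real. Thus, $\mu:\Pi\to\Z$ is invariant under
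conjugation by $T$, and so it extends to $G$ as stated.
\end{proof}

\section{A section with zeros}\label{thet}
The theta function $\vartheta(z)=\sum_{m\in\Z}\exp(-\pi m^2+2\pi imz)$ is
entire and not identically zero. It vanishes at $(1+i)/2$, and satisfies
\begin{equation}\label{per}
\vartheta(z+1)=\vartheta(z),\qquad
\vartheta(z+i)=e^{\pi-2\pi iz}\,\vartheta(z).
\end{equation}
We define a holomorphic function on $V$ by
\begin{equation}\label{the}
\Theta\,=\,e^{2\pi ix}\,\vartheta(z).
\end{equation}

\begin{lemma}\label{theta}
The function \eqref{the} has the following properties.
\begin{enumerate}
\item[(a)] $\Theta\circ\phi=\lambda^{-2\mu(\phi)}\Theta$ for every
$\phi\in G$.
\item[(b)] $\Delta\Theta=-4\pi^2\Theta$ in case {\rm(I)}, and\/
$\Delta\Theta=0$ in case {\rm(II)}.
\item[(c)] There is an infinite, closed, discrete set $Z\subset\C$ such that
the Hessian of $\Theta$ has rank $2$ where $z\notin Z$, and rank at most $1$
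where $z\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mapping $T$ replaces $(z,x)$ with $(z+i,\,x+z+i/2)$, and so it multiplies
$e^{2\pi ix}$ by $e^{2\pi iz-\pi}$. By \eqref{per}, $\Theta\circ T=\Theta$. The
translation by $v\in\Pi$ multiplies $\Theta$ by
$e^{2\pi ix(v)}=e^{-2\pi\beta\mu(v)}=\lambda^{-2\mu(v)}$. This proves (a).

On functions of $z$ and $x$ alone, $\Delta$ acts as $\partial_x^2$ in case (I),
and as $0$ in case (II), which gives (b). Finally,
\[
\Theta_{zz}\Theta_{xx}-\Theta_{zx}^2\,
=\,-4\pi^2e^{4\pi ix}\,[\vartheta\vartheta''-(\vartheta')^2].
\]
Let $Z$ be the zero set of the entire function
$\vartheta\vartheta''-(\vartheta')^2=\vartheta^2(\vartheta'/\vartheta)'$. By
\eqref{per}, $(\vartheta'/\vartheta)'$ is an elliptic function. It has poles at
the zeros of $\vartheta$. Hence it is nonconstant, and has infinitely many
zeros in $\C$, so that (c) follows.
\end{proof}

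\section{Metrics that are nowhere locally homogeneous}\label{inho}
On $\C^2\times V$, with the coordinates $t,s$ in $\C^2$, consider the
holomorphic Riemannian metric
\begin{equation}\label{hol}
g\,=\,\Theta\,dt^2+\,2\,dt\,ds\,+\,\gamma.
\end{equation}
It is nondegenerate everywhere, including the zeros of $\Theta$. We can now
state the main result, which is proved in Section~\ref{pfmn}.

\begin{theorem}\label{main}
For every $n\ge5$ there exists a compact complex manifold $M$ of dimension $n$,
with trivial canonical bundle, carrying a holomorphic Riemannian metric $g$
such that no nonempty open subset of $(M,g)$ is locally homogeneous. More
precisely, $(M,g)$ is a quotient of \eqref{hol}, and one may require that
either
\begin{enumerate}
\item[(i)] $n\ge5$ is arbitrary, and the zero set of the Ricci tensor is a
nonempty hypersurface, or
\item[(ii)] $n\ge6$ is arbitrary, $g$ is Ricci-flat, and\/ $\rank W=2$ precisely
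on the complement of a nonempty hypersurface.
\end{enumerate}
\end{theorem}

\begin{remark}
In case (II), with $k=0$, the metric \eqref{hol} equals
\[
2\,(ds\,dt+dp\,dz+dq\,dx)+\Theta\,dt^2.
\]
It is thus a Riemann extension of the flat connection on the space of the
variables $t,z,x$, with $s,p,q$ as the coordinates in the cotangent spaces.
Over $\R$, the tensor added in a Riemann extension can be chosen using cutoff
functions. Here this freedom is supplied by Lemma~\ref{theta}(a).
\end{remark}

\section{Proof of Theorem~\ref{main}}\label{pfmn}
We use (I) with $k=n-5$ for (i), and (II) with $k=n-6$ for (ii). Let
$\phi\in G$ act on $\C^2\times V$ by
\begin{equation}\label{act}
(t,s,v)\,\mapsto\,(\lambda^{\mu(\phi)}t,\ \lambda^{-\mu(\phi)}s,\ \phi(v)).
\end{equation}
By Lemmas~\ref{group} and~\ref{theta}(a), this action preserves each of the
three terms in \eqref{hol}. So do all translations of $\C^2$. The number
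$\lambda$ is a unit of $K=\Q(\sqrt5)$, with $\sigma(\lambda)=\lambda^{-1}$.
Therefore, $\operatorname{diag}(\lambda,\lambda^{-1})$ preserves the lattice
\[
\Lambda=\{(\xi+i\eta,\ \sigma(\xi)+i\sigma(\eta)):\xi,\eta\in\mathcal{O}\}
\subset\C^2.
\]
By Lemma~\ref{group} and Remark~\ref{susp},
$M=(\C^2\times V)/(\Lambda\rtimes G)$ is a compact complex manifold, to which
$g$ descends. Its canonical bundle is trivial, since $\Lambda\rtimes G$ consists
of affine transformations of determinant $1$.

Lemmas~\ref{curv}(c) and~\ref{theta}(b) give $\rho=2\pi^2\Theta\,dt^2$ in case
(I), which yields (i). In case (II) they give $\rho=0$. Then $W=R$, and (ii)
follows from Lemmas~\ref{curv}(d) and~\ref{theta}(c). This already shows that
$(M,g)$ is not locally homogeneous.

To obtain the same conclusion for all open subsets, we fix a point
$P\in\C^2\times V$, and prove that
\begin{equation}\label{cnt}
\begin{array}{l}
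\text{$z(F(P))$ takes only countably many values, as $F$ ranges}\\
\text{over the local isometries of \eqref{hol} defined near $P$.}
\end{array}
\end{equation}
Local isometries preserve $\rank R$. Thus, if $z(P)\in Z$, then
$z(F(P))\in Z$, and \eqref{cnt} holds.

Now let $z(P)\notin Z$. By Lemma~\ref{curv}(d), $F^*dt=c\,dt$ at $P$, for some
$c\ne0$. Both sides being parallel, this equality holds near $P$. Let $N$ and
$N'$ be the level sets of $t$ containing $P$ and $F(P)$. Then $F$ sends a
neighborhood of $P$ in $N$ into $N'$. By Lemma~\ref{curv}(b), it agrees there
with an affine isomorphism $\Phi:N\to N'$, defined on all of $N$.

We treat the Hessian $b$ of $\Theta$ as a tensor field on $N$ and on $N'$. For
vectors $w,w'$ tangent to a level set of $t$, and any vector $u$,
Lemma~\ref{curv}(c) gives
\[
2R(u,w,u,w')=-[dt(u)]^2\,b(w,w').
\]
Hence $c^2\Phi^*b=b$ near $P$ and, by analyticity, everywhere on $N$. In view
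of Lemma~\ref{theta}(c), $\Phi$ maps the set $\{z\in Z\}$ in $N$ onto the
analogous set in $N'$. The components of these sets are parallel hyperplanes,
and so $z\circ\Phi=a_1z+a_0$ for constants $a_1,a_0$ with $a_1Z+a_0=Z$. Such a
pair $(a_1,a_0)$ is determined by the images in $Z$ of two fixed elements of
$Z$. There are thus only countably many pairs, and \eqref{cnt} follows.

Since $z$ takes uncountably many values on every nonempty open set, no such set
can be locally homogeneous. This completes the proof.

\part{COMPACT CONFORMALLY SYMMETRIC MANIFOLDS}
All manifolds are now real. The scheme of Sections~\ref{homo} and~\ref{comp},
in which a plane wave is divided by a lattice of commuting isometries and a
dilation normalizing it, comes from \cite{dr10} and \cite{dt-hom}; quadratic
units appear in the latter paper. What is new is the choice of the weights, and
the use of two independent dilations. A unit group of higher rank also produces
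noncompact leaves in the manifolds of Oeljeklaus and Toma \cite{ot}.

\section{Homogeneous models}\label{homo}
With the notation of Section~\ref{wlat}, let the following data be given:
\begin{enumerate}
\item[(i)] a weight $\ell\ne0$, and real numbers $\alpha_+>1$ and
$\alpha_-=1-\alpha_+$;
\item[(ii)] two lists $\Omega_+,\Omega_-$, each with an involution of its set
of entries, such that every entry of $\Omega_\pm$ and its {\it partner\/} under
the involution add up to $2\alpha_\pm\ell$;
\item[(iii)] two entries $\omega,\omega'$ of one of these lists, possibly the
same entry, with $\omega+\omega'=2(\alpha-1)\ell$, where $\alpha$ is the number
$\alpha_\pm$ of that list.
\end{enumerate}
We impose on them two conditions:
\begin{enumerate}
\item[(iv)] in (iii), $\alpha\ne-1/2$ and, if $\alpha=-3/2$, neither of the two
entries is its own partner;
\item[(v)] the list $\Omega$ formed by $\ell$, $\Omega_+$ and $\Omega_-$ is
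cyclic and, if $d=3$, it contains $0$.
\end{enumerate}
We denote by $n-1$ the number of entries of $\Omega$, and assume that $n\ge4$.

Let $V=V_+\oplus V_-$, where $V_\pm$ has a basis indexed by $\Omega_\pm$. We
declare the inner product of two basis vectors to be $1$ if they correspond to
partners, and $0$ otherwise. For $\ve\in E$, let $C_\ve$ multiply the basis
vector of each entry $\psi$ of $\Omega_\pm$ by
$\exp\,(\psi-\alpha_\pm\ell)(\ve)$. By (ii), $C_\ve$ is a linear isometry of
$V$.

If $e,e'$ are the basis vectors of the two entries in (iii), we set
\[
Av=\la e,v\ra e'+\la e',v\ra e.
\]
The two entries are not partners, and they cannot both be their own partners,
since $\omega+\omega'\ne2\alpha\ell$. Thus, $\la e,e'\ra=0$, and at least one of
$e,e'$ is null. It follows that $A$ is self-adjoint, traceless and nonzero,
$A^3=0$, and $A^2=0$ if both $e,e'$ are null. Also, $A$ preserves $V_\pm$ and,
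by (iii),
\begin{equation}\label{cac}
C_\ve^{-1}AC_\ve=q^2A,\qquad\text{where}\quad q=\exp\ell(\ve).
\end{equation}
Our model is $\widehat M=(0,\infty)\times\R\times V$, with the metric
\eqref{met} for
\begin{equation}\label{kap}
\kappa(t,v)=f(t)\la v,v\ra+\la Av,v\ra,\qquad f(t)=-\alpha_+\alpha_-t^{-2}.
\end{equation}
It is one of the metrics of Roter \cite{roter}.

\begin{lemma}\label{ecs}
The $n$-dimensional manifold $(\widehat M,g)$ is ECS and geodesically
incomplete. If the two entries in {\rm(iii)} are distinct, it has rank one,
and\/ $\D^\perp=\operatorname{Ker}dt$.
\end{lemma}

\begin{proof}
Let $a=\la A\,\cdot\,,\cdot\,\ra$. Lemma~\ref{curv}(c) gives
$R=-dt^2\wedge(f\gamma+a)$ and $\rho=(2-n)f\,dt^2$. As
$dt^2\wedge g=dt^2\wedge\gamma$, we get $W=-dt^2\wedge a\ne0$. Thus, $W$ is
parallel by Lemma~\ref{curv}(a), while $\rho$ is not, $f$ being nonconstant. If
$e\ne e'$, the image of $W$ is spanned by the independent forms
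$dt\wedge\la e,dv\ra$ and $dt\wedge\la e',dv\ra$, whose only common factors are
the multiples of $dt$. Finally, by \eqref{lcc}, $t\mapsto(t,0,0)$ is a
geodesic, and it cannot be extended to $t=0$.
\end{proof}

\section{Compact quotients}\label{comp}
For $t>0$, define an operator $S(t)$ on $V$ by
\[
S(t)=\sum_{j\ge0}c_j\,t^{\alpha_\pm+2j}A^j\quad\text{on }V_\pm,\qquad c_0=1,
\quad c_j=\frac{c_{j-1}}{2j(2\alpha_\pm+2j-1)}.
\]
The sum includes only those $j$ for which $A^j\ne0$ on $V_\pm$. By (iv), the
denominators which occur are nonzero. Since
$\alpha_\pm(\alpha_\pm-1)=-\alpha_+\alpha_-$, termwise differentiation yields
\begin{equation}\label{ode}
\ddot S=(f+A)S.
\end{equation}
On each $V_\pm$, the operator $S(t)$ is a polynomial in the nilpotent
self-adjoint operator $A$, with a nonzero constant term. Hence $S(t)$ is
invertible, and $S(t),\dot S(t)$ are self-adjoint and commute.

We let an element $h=(r,w)$ of the vector space $H=\R\oplus V$ act on
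$\widehat M$ by
\begin{equation}\label{hei}
h(t,s,v)=(t,\ s+r-\la\dot u,\,v+u/2\ra,\ v+u),\qquad u=S(t)w.
\end{equation}
For $\ve\in E$ and $q=\exp\ell(\ve)$, we also set
\begin{equation}\label{dil}
\delta_\ve(t,s,v)=(t/q,\ qs,\ C_\ve v).
\end{equation}

\begin{lemma}\label{isom}
Formulae \eqref{hei} and \eqref{dil} define isometric actions of the additive
groups $H$ and $E$. The group $H$ is simply transitive on each level set of
$t$. Every $\delta_\ve$ normalizes $H$, and conjugation by $\delta_\ve$ is
diagonal in the obvious basis of $H$, indexed by $\Omega$, with the eigenvalue
$\exp\psi(\ve)$ for the entry $\psi$.
\end{lemma}

\begin{proof}
Pulling $g$ back under \eqref{hei} adds to it the term
$\la(f+A)u-\ddot u,\,2v+u\ra\,dt^2$, which is zero by \eqref{ode}. The composite
of the mappings \eqref{hei} for $h_1$ and $h_2$ differs from the mapping for
$h_1+h_2$ by the translation of $s$ through
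$(\la\dot u_2,u_1\ra-\la\dot u_1,u_2\ra)/2$. This vanishes, as $S$ and $\dot S$
are self-adjoint and commute. Simple transitivity follows from invertibility of
$S(t)$.

The mapping \eqref{dil} is an isometry in view of \eqref{cac} and the relation
$f(t/q)=q^2f(t)$. Conjugation by $\delta_\ve$ replaces $r$ and $u(t)$ in
\eqref{hei} with $qr$ and $C_\ve u(qt)$. For $w\in V_\pm$, \eqref{cac} gives
\[
C_\ve S(qt)w=S(t)\,q^{\alpha_\pm}C_\ve w.
\]
The last claim now follows from the definition of $C_\ve$.
\end{proof}

\begin{proposition}\label{quot}
For any data {\rm(i)} -- {\rm(v)}, the manifold $(\widehat M,g)$ is
homogeneous, and has a compact isometric quotient $M$ which is a torus bundle
over a torus of dimension $d-1$. If $\ell(U)$ is dense in $\R$, then every leaf
of\/ $\operatorname{Ker}dt$ is dense in $M$, and the same is true in every
finite covering of $M$.
\end{proposition}

\begin{proof}
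Homogeneity is clear from Lemma~\ref{isom}, since $\ell\ne0$. We identify
$(0,\infty)\times H$ with $\widehat M$ by sending $(t,h)$ to $h(t,0,0)$. Then
$H$ acts by translations of the second factor, while
$\delta_\ve(t,h)=(t/q,\,\delta_\ve h\delta_\ve^{-1})$.

Suppose first that $d=2$. The group $U\cong\Z$ acts freely, properly and
cocompactly on $(0,\infty)$. By (v) and Lemmas~\ref{isom} and~\ref{latt}, it
preserves a lattice $\Lambda\subset H$. Remark~\ref{susp} now provides
$M=\widehat M/(\Lambda\rtimes U)$.

Now let $d=3$. We write $H=\R h_0\oplus H'$, where $h_0$ is the basis vector of
one zero entry of $\Omega$, and $H'$ is spanned by the other basis vectors.
Removing a zero entry leaves the list cyclic, so that $H'$ contains a
$U$-invariant lattice $\Lambda$. Choose a linear functional $\ell'$ on $E$,
independent of $\ell$. As $\R h_0$ commutes with all $\delta_\ve$, we obtain an
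isometric action of $U$ by letting $\ve$ act as $\delta_\ve$ followed by
$\ell'(\ve)h_0$. Using $-\log t$ and the coefficient of $h_0$ as coordinates,
we identify $\widehat M$ with $\R^2\times H'$. Then $\ve$ acts linearly on
$H'$, and translates $\R^2$ by $(\ell(\ve),\ell'(\ve))$. This identifies $U$
with a lattice of translations of $\R^2$, and Remark~\ref{susp} again provides
$M=\widehat M/(\Lambda\rtimes U)$.

The preimage in $\widehat M$ of a leaf of $\operatorname{Ker}dt$ in $M$ is the
set on which $\log t$ lies in a fixed coset of $\ell(U)$. For a finite covering
of $M$, the group $\ell(U)$ is replaced by a subgroup of finite index. This
proves the final clause.
\end{proof}

\section{Examples in all dimensions}\label{alld}

\begin{theorem}\label{alldim}
In every dimension $n\ge5$ there exists a compact, locally homogeneous,
geodesically incomplete ECS manifold. If $n\ge7$, it may be chosen to have rank
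one.
\end{theorem}

The first assertion, for odd $n$, is the result of \cite{dt-hom}.

\begin{proof}
Let $d=2$, so that $\ell_2=-\ell_1$, and let $\nu\in\{1,2\}$ have the parity of
$n$. We write an integer $j$ for the weight $j\ell_1$, and set
\[
\Omega_-=(2-n,\,4-n,\,\dots,\,\nu-2),\quad\ell=\nu,\quad
\Omega_+=(\nu+2,\,\nu+4,\,\dots,\,n-2).
\]
The resulting list $\Omega$ has $n-1$ entries. It is invariant under
$j\mapsto-j$, that is, cyclic. With the order-reversing involutions of
$\Omega_\pm$, we have (i) and (ii) for $\alpha_\pm=(\nu\pm n)/(2\nu)$.

As $n\ge\nu+4$, both $\omega=2-n$ and $\omega'=-\nu-2$ occur in $\Omega_-$.
Their sum is $-n-\nu=2(\alpha_--1)\nu$, as required in (iii), and they are
distinct if $n\ge7$. Since $n/\nu\ge3$, we have $\alpha_-\le-1$. The equality
$\alpha_-=-3/2$ holds only for $n=8$; in this case $\Omega_-$ has four entries,
none of which is its own partner. Thus, (iv) holds, and we may apply
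Lemma~\ref{ecs} and Proposition~\ref{quot}.
\end{proof}

\section{Dense leaves}\label{dens}

\begin{theorem}\label{dense}
In each dimension $n=100+16j$, $j=0,1,2,\dots$, there exists a compact rank-one
ECS manifold $M$, of the neutral signature, such that every leaf of $\D^\perp$
is dense in $M$. The same is true in all finite coverings of $M$. In
particular, none of them is a bundle over the circle with the leaves of
$\D^\perp$ as its fibres.
\end{theorem}

\begin{proof}
Let $d=3$, $\ell=\ell_1$, $\alpha_+=3/2$ and $\alpha_-=-1/2$. Partners must
then add up to $3\ell_1$ in $\Omega_+$, and to $-\ell_1$ in $\Omega_-$.

Consider the cyclic list $B$ of the sixteen weights
\[
0,\qquad\pm\ell_a,\qquad2\ell_a,\qquad\ell_a-\ell_b\qquad
(a,b\in\{1,2,3\},\ a\ne b).
\]
It splits into a list $B_+$ consisting of the two pairs
\[
(\ell_1,\ 2\ell_1),\qquad(\ell_1-\ell_2,\ \ell_1-\ell_3),
\]
and a list $B_-$ consisting of the six pairs
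\[
\begin{array}{lll}
(0,\ -\ell_1),&\quad(-\ell_2,\ \ell_2-\ell_1),&
\quad(2\ell_2,\ \ell_3-\ell_2),\\[2pt]
(\ell_2,\ \ell_3),&\quad(-\ell_3,\ \ell_3-\ell_1),&
\quad(2\ell_3,\ \ell_2-\ell_3).
\end{array}
\]
By \eqref{sum}, each pair in $B_+$ has the sum $3\ell_1$, and each pair in
$B_-$ has the sum $-\ell_1$.

Let $\Psi$ be the cyclic list of the six weights $\pm\ell_a$. We denote by
$B_\pm+\Psi$ the list of all sums $\chi+\psi$, indexed by the pairs
$(\chi,\psi)\in B_\pm\times\Psi$. If $\chi,\chi'$ form one of the pairs above,
we declare $\chi+\psi$ and $\chi'-\psi$ to be partners. Now let
\begin{itemize}
\item $\Omega_+$ consist of $B_++\Psi$ and $j$ copies of $B_+$;
\item $\Omega_-$ consist of $B_-+\Psi$, $j$ copies of $B_-$, and one additional
pair $(\ell_2,\ell_3)$.
\end{itemize}
Then (ii) holds. The list $\Omega$ is the union of $B+\Psi$, $j$ copies of $B$,
and $(\ell_1,\ell_2,\ell_3)$. Hence it is cyclic, and has $96+16j+3=n-1$
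entries.

The list $B_++\Psi$ contains the distinct entries $\omega=\ell_1-\ell_1=0$ and
$\omega'=2\ell_1-\ell_1=\ell_1$. Their sum equals $2(\alpha_+-1)\ell$, which
gives (iii). Condition (iv) holds since $\alpha=3/2$, and (v) since
$0\in\Omega$. No entry is its own partner, and so the signature is neutral.

By Lemma~\ref{ecs} and Proposition~\ref{quot}, we obtain a compact rank-one ECS
manifold with $\D^\perp=\operatorname{Ker}dt$. The homomorphism
$\ell(\ve)=\log\ve$ is injective on $U\cong\Z^2$. Its image is therefore dense
in $\R$, and the final clause of Proposition~\ref{quot} completes the proof.
\end{proof}

\section{Further comments}\label{comm}
The construction in Part II has many variants. Given $a_1,\dots,a_m\in\C$ with
zero sum, one may replace $\Theta$ by
\[
e^{2\pi imx}\,\vartheta(z+a_1)\cdots\vartheta(z+a_m),
\]
and $\lambda$ in \eqref{act} by $\lambda^m$. By \eqref{per}, the metric again
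descends to the compact quotient. If all $a_j$ are zero and $m\ge3$, the
curvature vanishes to order $m-2$ along a hypersurface. Consequently, for
holomorphic metrics on compact complex manifolds of dimension five, no fixed
finite number of derivatives of the curvature at one point can detect flatness.

The manifolds of Theorem~\ref{main} also carry flat metrics, obtained by
omitting $\Theta\,dt^2$ from \eqref{hol}. We do not know whether a compact
complex manifold with a holomorphic Riemannian metric must always admit {\it
some\/} locally homogeneous one. Nor do our examples address the narrower
conjecture of \cite{bd} about $\mathrm{SL}(2,\C)$-structures in odd dimensions.

Finally, the manifolds of Theorem~\ref{dense} are torus bundles over the
$2$-torus, and so they do fibre over the circle, with fibres other than the
leaves of $\D^\perp$. We do not claim that $100$ is the least dimension in
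which dense leaves occur.

\end{document}
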